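# Global exact controllability of the two-phase Stefan problem in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the classical two-phase Stefan problem, without surface tension, in a bounded domain of $\mathbb R^n$, $n\ge2$. Two heat sources act on arbitrarily small balls, one inside a liquid drop and one in the surrounding solid. We prove that the temperature and the free boundary can be driven exactly, in any positive time, from any smooth physical solution to any other, and also to zero temperature with a prescribed analytic interface. No smallness or closeness is assumed. If the interface may cross the control region, one ball suffices in a convex domain, and the interface may have any topology. The proof combines an observability inequality for a forward–backward system with a deformation argument in which the two phases take turns moving the interface.

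## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a smooth bounded connected open set, and let $d_\pm>0$. An *interface* is a smooth compact connected hypersurface $\Gamma\subset\Omega$, together with a labelling of the two components of $\Omega\setminus\Gamma$ as the liquid $\Omega_+$ and the solid $\Omega_-$. An *isotopy* is a continuous path of interfaces. Let $\nu$ be the unit normal pointing into the solid and $V$ the normal velocity. For an open set $\omega\subset\Omega$, we study

$$
\begin{cases}
\partial_tu_\pm-d_\pm\Delta u_\pm=c\,1_\omega&\text{in }\Omega_\pm(t),\\
u_\pm=0&\text{on }\partial\Omega_\pm(t),\\
V=-d_+\partial_\nu u_++d_-\partial_\nu u_-&\text{on }\Gamma(t).
\end{cases}\tag{1}
$$

A *solution* is a $C^1$ family of interfaces together with temperatures $u_\pm\in H^{2,1}$ whose gradients are continuous up to the interface. We write $\Sigma$ for the space-time interface.

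A *regular trajectory* is a solution on an open time interval such that $c$ vanishes near $\Sigma$, $\Sigma$ is real-analytic, and $u_\pm$ extend analytically across $\Sigma$. There are two basic examples.

- *Rest states*: $u=0$, $c=0$, and $\Gamma$ is any analytic interface.
- *Physical solutions*: $c=0$, $u_+>0>u_-$, and the solution is $C^\infty$ up to the boundary of each phase. They exist locally in time for smooth compatible data [16], and they are regular by Proposition 5 below.

Our main result is the following.

**Theorem 1.** *Let $\omega=\omega_+\cup\omega_-$, where $\omega_\pm\subset\subset\Omega$ are balls with disjoint closures. Call an interface a drop if $\Omega_+\cup\Gamma$ is diffeomorphic to a closed ball and $\overline\omega_\pm\subset\Omega_\pm$. Let $T>0$, and let $(u^0,\Gamma^0)$ and $(u^1,\Gamma^1)$ be regular trajectories, defined near $t=0$ and $t=T$ respectively, such that $\Gamma^0(0)$ and $\Gamma^1(T)$ are drops. Then there exist $c\in L^2(\omega\times(0,T))$ and a solution of (1) such that*

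$$
(u,\Gamma)|_{t=0}=(u^0,\Gamma^0)|_{t=0},\qquad (u,\Gamma)|_{t=T}=(u^1,\Gamma^1)|_{t=T},\tag{2}
$$

*and $\Gamma(t)$ is a drop for every $t$.*

**Theorem 2.** *Let $\Omega$ be convex and let $\omega\subset\Omega$ be a ball. Let $T>0$ and two regular trajectories be given, such that $\Gamma^0(0)$ and $\Gamma^1(T)$ are isotopic and both meet $\omega$. Then (2) can be achieved by a control $c\in L^2(\omega\times(0,T))$ that vanishes near the moving interface.*

**Corollary 1.** *In both theorems, the first trajectory may be any physical solution on $[0,t_0]$. The second may be any physical solution on $[T-t_0,T]$, or any rest state.*

**Remark 1.** As in [1], no sign is imposed on the controlled temperatures, so supercooling and superheating occur. For a target at rest, the maximum principle shows that this is in general unavoidable; see [1, Section 5.1]. We do not estimate the cost, and our controls need not be small when the two states are close.

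Let us place these results among earlier ones. Araújo, Fernández-Cara, Límaco and Souza [1] treated (1) for $n=1$, with one control in each phase. They reached zero temperature and a prescribed interface position from small data and a nearby initial position. Also in one dimension, Bárcena-Petisco, Fernández-Cara and Souza [3] proved local controllability to trajectories for the one-phase problem. The flatness method is applied to that problem in [6, 9], and two-phase stabilization is studied in [14].

Much less is available in higher dimensions. Demarque and Fernández-Cara [8] control the temperature, but not the interface, in a regularized planar model. Geshkovski and Maity [11] obtain local null controllability of both in a periodic strip, for one phase and with surface tension. They leave open the case without surface tension, as well as global results and general geometries. We know of no earlier exact controllability theorem for the interface of the classical problem with $n\ge2$.

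Three features separate the present problem from its one-dimensional version.

- *The condition on the final interface is infinite-dimensional.* The linearized interface equation resembles the half-heat equation, which is not null controllable from a localized region [13]. We therefore never prescribe both end interfaces in a linearized problem. To reach a trajectory, we fix the final interface and leave the initial one free.
- *The problem is ill-posed when the temperatures change sign.* We work with norms that are analytic along the interface.
- *A single phase cannot produce every shape.* Heating one phase preserves its harmonic moments, up to sources in $\omega$ [21]. However, the liquid and the solid preserve different moments. By alternating between them we carry the interface to the control region, where no obstruction remains.

The use of large excursions is in the spirit of Coron's return method [7]. Runge approximation was used to move curves by Glass and Horsin [12]. The Gevrey cut-off of Cauchy data comes from the flatness method, and our description of shapes from the theory of quadrature domains [22].

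Section 2 contains a general form of the theorems and the well-posedness theory. Section 3 proves the observability inequality. The controls are constructed in Section 4. Section 5 proves the regularity of physical solutions and lists open questions.

## 2. Preliminaries

### 2.1. Reformulation of the main results

Fix a relatively closed set $K\subset\Omega$. An interface is *admissible* if it avoids $K$ and $\omega$ meets both of its phases. This is an open condition.

**Theorem 3.** *Let $\Gamma^\flat$ be an analytic interface, with signed distance $r$, positive in the solid. Assume that, for some small $\delta_0>0$, we have $\{-\delta_0<r<0\}\subset\omega$ and the parallel interfaces $\{r=a\}$, $0<a\le\delta_0$, are admissible. Let $T>0$ and two regular trajectories be given, such that $\Gamma^0(0)$ and $\Gamma^1(T)$ are joined to $\{r=\delta_0\}$ by isotopies of admissible interfaces. Then (2) can be achieved through admissible interfaces, with a control vanishing near $\Sigma$.*

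For Theorem 1, take $K=\overline\omega$ and $\Gamma^\flat=\partial\omega_+$. By the disc theorem [19], the region between a drop and a sphere slightly larger than $\partial\omega_+$ is diffeomorphic to $S^{n-1}\times[0,1]$. This gives the isotopies.

For Theorem 2, take $K=\emptyset$. Shrink each of the two interfaces by homotheties centred at one of its points in $\omega$. The interfaces remain admissible and end up inside $\omega$. There they are joined by a rescaled copy of the given isotopy. Take one of the small copies as $\Gamma^\flat$.

### 2.2. Analytic norms

Fix an analytic interface $\Gamma$, with phases $\Omega_\pm$. Use coordinates $x=y+r\nu(y)$, $y\in\Gamma$, for $|r|<5\delta$, with $\delta$ small. Put

$$
O=\Omega\setminus\{|r|\le3\delta\},\qquad O_\pm=O\cap\Omega_\pm,\qquad \omega_0=\omega\cap O .
$$

The sets $O_\pm$ are connected. If $\Gamma$ is admissible, we take $\delta$ so small that $\omega_0$ meets both of them. We write $P=\partial_t-d\Delta$, with $d=d_\pm$ in $\Omega_\pm$, and treat a pair of functions on $\Omega_\pm$ as a single function.

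Let $X_1,\dots,X_n$ be the projections on $T\Gamma$ of the coordinate vector fields, so that $\Delta_\Gamma=\sum X_j^2$. Let $Z_j=\chi(r)X_j$, where $\chi=1$ on $[-\delta,\delta]$ and $\operatorname{supp}\chi\subset(-2\delta,2\delta)$. We also fix a cut-off $\zeta$ supported in $(-\delta,\delta)$ and equal to $1$ on $[-\delta/2,\delta/2]$.

Throughout, $\tau$ is small, $\beta=3/5$, and time intervals have length between $\tau/2$ and $2\tau$. **Constants $C$ are independent of $\tau$**, while $C_\tau$ may depend on it. For a radius $\rho(t)\le(6\tau)^\beta$ and a space-time norm $E$, set

$$
\|f\|_{E,\rho}=\sum_{k\ge0}\frac1{k!}\max_{|I|=k}\|\rho^kZ^If\|_E ,
$$

where $Z^I=Z_{i_1}\cdots Z_{i_k}$. By Leibniz' rule, product estimates carry over to these norms. A function holomorphic in $y$ on a fixed complex neighbourhood of $\Gamma$ has uniformly bounded norms. Conversely, a finite norm with positive radius gives holomorphy on a neighbourhood depending only on the radius [17].

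Fix $p>n+2$, and let $q=p$ or $q=7/5$. We use the following spaces.

- $\mathbb W=W^{2,1}_q$. If $q=p$, we add $\|f\|_\infty+\|\nabla f\|_\infty$ to the norm.
- $\mathbb F=L^q_t(W^{1-1/q,q}(\Gamma))$.
- $\mathbb G$, with norm $\|g\|_{L^q_t(W^{2-1/q,q}(\Gamma))}+\tau^{1/(2q)}\big(\|g_t\|_{L^q}+\tau^{-1}\|g\|_{L^q}\big)$.

For $q=p$, both $\mathbb W$ and $\mathbb G$ are algebras.

**Lemma 1.** *Let $t_0$ be the initial time, and assume $|\rho'|\le C|t-t_0|^{\beta-1}$. Let $Pf=F$, with $f=g$ on $\Gamma$, $f=0$ on $\partial\Omega$ and $f(t_0)=0$. If $q=p$, assume $g(t_0)=0$. Then*

$$
\|f\|_{\mathbb W,\rho}+\big\|(f_t,\nabla^2f,|t-t_0|^{-1/2}\nabla f)\big\|_{L^q,\rho}+\|\nabla f|_\Gamma\|_{\mathbb F,\rho}\le C\big(\|F\|_{L^q,\rho}+\|g\|_{\mathbb G,\rho}\big).
$$

*The same holds with time reversed.*

*Proof.* Without the fields $Z^I$, this is the $L^q$ theory of [15, Ch. IV, §9], applied after extending the data by zero to a time interval of length one. By scaling, the $\mathbb G$-norm controls the trace norm of the extension. No compatibility condition is needed when $q<3/2$. Hardy's inequality in time and interpolation give

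$$
\big\||t-t_0|^{-1/2}\nabla f\big\|_{L^q}\le C\|f\|_{\mathbb W}\qquad\text{if }f(t_0)=0.\tag{3}
$$

The $Z_j$ contain no $\partial_r$, and all coefficients are analytic in $y$. By Cauchy's estimates, a $j$-fold commutator of the $Z$'s with $\Delta$ or $\nabla$ therefore has the same order, and its coefficients are bounded in $C^1$ by $C^{j+1}j!$.

Put $f_I=\rho^kZ^If$ and $A_k=\max_{|I|=k}\|f_I\|_{\mathbb W}/k!$. With $I=(i_1,I')$,

$$
Pf_I=\rho^kZ^IF+k\rho'Z_{i_1}f_{I'}+\text{commutators}.
$$

Let $B_k$ be the $k$-th term of the norm of the data. By induction and (3), each $A_k$ is finite and

$$
A_k\le CB_k+C\tau^{\beta-1/2}A_{k-1}+C\sum_{j\ge1}(C\tau^\beta)^jA_{k-j}.
$$

Sum over $k$ and absorb. The remaining norms follow from (3), the commutator bounds and the trace theorem. ∎

The next lemma shows that integration in time gains one tangential derivative.

**Lemma 2.** *Let $\sigma(t)=|t-t_*|\le6\tau$, where $t_*$ is not interior to the time interval, and let $\rho=\sigma^\beta$. If $h$ vanishes at the endpoint farther from $t_*$, then*

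$$
\|\sigma h\|_{\mathbb G,\rho}\le C\tau^\kappa\|\sigma h_t\|_{\mathbb F,\rho},\qquad \kappa=\tfrac1{2p}.
$$

*If $\sigma\ge\tau$, the factors $\sigma$ may be omitted.*

*Proof.* For $|I|=k$, Hardy's inequality gives

$$
\|\rho^kX^Ih\|_{\mathbb F}\le \frac{C}{k+1}\|\sigma\rho^kX^Ih_t\|_{\mathbb F}.
$$

This controls $\partial_t(\sigma\rho^kX^Ih)$ and the terms of order zero. For the extra derivative, write $\sigma\rho^kX_jX^Ih=\sigma^{1-\beta}\rho^{k+1}X_jX^Ih$ and apply the inequality with $k+1$. The gained factor turns $1/k!$ into at most $1/(k+1)!$. Finally, if $\sigma\ge\tau$, multiplication by $(\sigma/\tau)^{\pm1}$ is bounded on $\mathbb G$. ∎

### 2.3. Reference solutions

Let $\Gamma_\lambda=\{r=h^0(\lambda,y)\}$ be an analytic family with $\Gamma_0=\Gamma$. Let $a_\pm(\lambda,y)$ be analytic functions such that its normal velocity is $-d_+a_++d_-a_-$. Fix $M$. A *clock* is a function $\lambda(t)$ of Gevrey class $3/2$ on $J=[-\tau,\tau]$ with

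$$
|\lambda|\le M\tau,\qquad|\lambda'|\le M,\qquad|\lambda''|\le M/\tau .
$$

Put $\bar h(t,y)=h^0(\lambda(t),y)$.

**Lemma 3.** *There is $\delta_1>0$, independent of small $\tau$ and of the clock, such that the problem*

$$
P\tilde u_\pm=0,\qquad \tilde u_\pm=0\ \text{ and }\ \partial_\nu\tilde u_\pm=\lambda'a_\pm(\lambda,\cdot)\ \text{ on }\{r=\bar h\}
$$

*has a solution on $\{|r|<\delta_1\}\times J$. This solution is smooth in $t$ and holomorphic in $x$ on a fixed complex neighbourhood.*

*Proof.* Work in a chart, with $r-\bar h$ as the new variable $r$. Let $\mathcal J$ denote integration from $r=0$. The function $v=\partial_r^2\tilde u$ must solve

$$
v=\mathcal K_1\mathcal Jv+\mathcal K_2\mathcal J^2v+v_0 .
$$

Here $\mathcal K_1$ has order one in $y$, while $\mathcal K_2$ has order two in $y$ and order one in $t$. The coefficients are holomorphic in $(\lambda,r,y)$ and affine in $\lambda'$.

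For $b\in[1/2,1]$, use the algebra norm $\sum_j(bR)^j(j!)^{-3/2}\sup|\partial_t^jf|$. The supremum is over $J$ and over the $y$-polydisc dilated by $b$. If $R=R(\tau)$ is small, the norms of $\lambda$ and $\lambda'$ are at most $2M\tau$ and $2M$. The coefficients are then bounded independently of $\tau$. When $b$ decreases by $\epsilon$,

$$
\|\mathcal K_1\|\le C\epsilon^{-1},\qquad\|\mathcal K_2\|\le C\epsilon^{-2}+C_\tau\epsilon^{-3/2}.
$$

In the supremum norm over complex $|r|<2\delta_1$ with weight $e^{-N|r|/\delta_1}$, we have $\|\mathcal J\|\le\delta_1/N$. Taking $\epsilon=1/(2N)$, the $N$-th term of the Neumann series is bounded by

$$
C_\tau e^{2N}\big(C\delta_1+C_\tau N^{-1/2}\big)^N .
$$

The series converges if $\delta_1$ is small, regardless of $C_\tau$. The Taylor coefficients in $r$ are determined recursively, so the local solutions patch together. ∎

The same uniqueness shows that $\tilde u=0$ on time intervals where $\lambda'=0$. If the data come from a regular trajectory, then $\tilde u$ coincides with that trajectory on intervals where $\lambda'=1$.

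Take $5\delta<\delta_1$. A *reference* is an $H^{2,1}$ function $\bar u$ that equals $\tilde u$ for $|r|\le3\delta$ and vanishes on $\partial\Omega$. The pair $(\bar u,\bar h)$ solves the Stefan problem with the source $P\bar u$, which is supported in $\overline O$. The following lemma moves most of this source into $\omega_0$.

**Lemma 4.** *Let $I$ be an open interval and $F\in L^2(O\times I)$. Then $F=Pz+c_0+f$, where $z\in C_c^\infty(O\times I)$, $c_0\in C_c^\infty(\omega_0\times I)$, and $\|f\|_{L^2}$ is as small as we wish. If $\int_IF\,dt=0$, we can require $\int_I c_0\,dt=\int_If\,dt=0$.*

*Proof.* A function orthogonal to all $Pz+c_0$ solves the backward heat equation and vanishes on $\omega_0\times I$. It is analytic in $x$, hence zero. Similarly, a function orthogonal to all $\partial_t(Pz+c_0)$ has zero time derivative. It is therefore zero if its time mean is zero. ∎

### 2.4. Well-posedness near a reference

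We look for $u=\bar u+w$ and $\Gamma(t)=\{r=\bar h+h\}$, with source $P\bar u+e$ and with $w(-\tau)=0$. We consider two conditions on the interface:

- **(F)** $h(-\tau)=0$;
- **(B)** $h(\tau)=0$. In this case we assume $\lambda'=0$ on $[-\tau,-\tau/4]$.

**Proposition 1.** *For small $\tau$ there is $\varepsilon_\tau>0$ with the following property. In both cases, every $e\in L^2(O\times J)$ with $\|e\|\le\varepsilon_\tau$ determines a solution $(w,h)$, which vanishes for $e=0$. Moreover:*

1. *After flattening the interface, $w$ is Lipschitz in $e$, with values in $H^{2,1}$ and, for $|r|<2\delta$, in $\mathbb W$ with $q=p$.*
2. *For every $j$, the functions $h$, $h_t$ and $\nabla w_\pm|_{\Gamma(t)}$ are Lipschitz in $e$ for the norm of $L^\infty_t(C^j(\Gamma))$ with radius $(3\tau)^\beta$.*
3. *Weak convergence of $e$ implies convergence in the norms of item 2, and convergence of $w$ in $L^2$.*
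4. *In case (F), the solution up to time $t$ depends only on $e$ up to time $t$.*

*The threshold $\varepsilon_\tau$ and all constants depend on $\bar u$ only through $\tilde u$.*

*Proof.* Let $z$ solve $Pz=e$ in $\Omega_\pm$ with zero data. Let $\xi$ be a cut-off with $\xi=0$ for $|r|\le2\delta$ and $\xi=1$ outside $\{|r|<5\delta/2\}$. Then $w-\xi z$ has the source $e'=d[\Delta,\xi]z$. By interior regularity, $e\mapsto e'$ is compact from $L^2$ to $L^p$. Moreover, $Z_je'=0$.

Take $q=p$. Put $\rho=(5\tau-t)^\beta$ in case (F) and $\rho=(5\tau+t)^\beta$ in case (B). The unknown is $S=h_t$, in a small ball for $\|\cdot\|_{\mathbb F,\rho}$. By Lemma 2,

$$
\|h\|_{\mathbb G,\rho}\le C\tau^\kappa\|S\|_{\mathbb F,\rho}.
$$

Extend $h$ to $\Omega_\pm$ by Lemma 1, solving forward in case (F) and backward in case (B). Let $H$ be this extension plus $\bar h$. Then $\|H\|_{\mathbb W,\rho}\le C\tau^\kappa$.

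The change of variables $r\mapsto r+\zeta(r)H$ turns $w-\xi z$ into a function $\hat w$ such that

$$
P\hat w=e'+N(H)\hat w,\qquad \hat w|_\Gamma=-\tilde u(t,\bar h+h,y).\tag{4}
$$

The expression $N(H)\hat w$ is a combination of $\nabla^2\hat w$, $\nabla\hat w$, $H_t\nabla\hat w$ and $\nabla^2H\,\nabla\hat w$. Its coefficients are supported in $|r|<\delta$ and analytic in $(y,H,\nabla H)$, and $N(0)=0$. Hence

$$
\|N(H)\hat w\|_{L^p,\rho}\le C\tau^\kappa\|\hat w\|_{\mathbb W,\rho},
$$

and $N$ is Lipschitz in $H$. The boundary value in (4) vanishes at $t=-\tau$ in both cases. Thus Lemma 1 solves (4). The Stefan condition becomes $S=S'$, where

$$
S':=-\big(d_+\nabla u_+-d_-\nabla u_-\big)\cdot\nabla(r-\bar h-h)\big|_{r=\bar h+h}-\bar h_t .
$$

On $\{r=\bar h\}$, the first and second space derivatives of $\tilde u$ are determined by the Cauchy data and the equation. They are polynomials in $\lambda'$ with coefficients analytic in $(\lambda,y)$. So they are $O(1)$, and their time derivatives are $O(1/\tau)$.

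Expand in powers of $h$. The $\mathbb G$-norm of the boundary value in (4), and the $\mathbb F$-norm of the part of $S'$ not involving $w$, are both at most $C\|h\|_{\mathbb G,\rho}+C_\tau\|h\|_{\mathbb G,\rho}^2$. Therefore

$$
\|\hat w\|_{\mathbb W,\rho}+\|S'\|_{\mathbb F,\rho}\le C\|e'\|_{L^p}+C\tau^\kappa\|S\|_{\mathbb F,\rho}+C_\tau\|S\|_{\mathbb F,\rho}^2 ,
$$

and the corresponding estimate holds for differences. We first choose $\tau$ small, and then the ball and $\varepsilon_\tau$. The map $S\mapsto S'$ is then a contraction, and its fixed point is Lipschitz in $e'$.

This gives item 1. Since $\rho\ge(4\tau)^\beta$, any fixed number of further tangential derivatives is controlled at radius $(3\tau)^\beta$. With the formula for $S'$, this gives item 2. Item 3 follows from the compactness of $e\mapsto e'$. In case (F), every operation in the iteration is causal, which gives item 4. ∎

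## 3. Observability of a linearized system

In this section $\Gamma$ is admissible, and $(u,\Gamma(t))$ is a solution in case (B) with $\|e\|\le\varepsilon$. The number $\varepsilon$ is small depending on $\tau$. All estimates are uniform with respect to such solutions.

### 3.1. The adjoint system

For $g\in L^2(O\times(0,\tau))$, extended by zero, consider

$$
\begin{cases}
-\partial_t\varphi_\pm-d_\pm\Delta\varphi_\pm=g&\text{in }\Omega_\pm(t),\\
\varphi_\pm=\psi\ \text{ on }\Gamma(t),\qquad\varphi=0&\text{on }\partial\Omega,\\
D_t\psi+d_+\partial_\nu u_+\,\partial_\nu\varphi_+-d_-\partial_\nu u_-\,\partial_\nu\varphi_-=0&\text{on }\Gamma(t),\\
\varphi(\tau)=0,\qquad\psi(-\tau)=0 .
\end{cases}\tag{5}
$$

Here $D_t$ is the time derivative along the normal motion. The change of variables $r\mapsto r+\zeta(r)(\bar h+h)(t,y)$ turns (5) into

$$
L\hat\varphi:=-\hat\varphi_t-\sum a_{ij}\partial_{ij}\hat\varphi+\sum b_i\partial_i\hat\varphi=g,\qquad
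\psi_t=A_+\cdot\nabla\hat\varphi_++A_-\cdot\nabla\hat\varphi_- .\tag{6}
$$

By Proposition 1, the following bounds hold in the supremum norms of radius $(3\tau)^\beta$, with any fixed number of tangential derivatives:

- $a_{ij}-d\,\delta_{ij}=O(\tau)$;
- $\nabla_{t,x}a_{ij}$, $b_i$ and $A_\pm$ are $O(1)$;
- $A_\pm=O(C_\tau\varepsilon)$ for $t\le-\tau/4$.

Write $N(t)=\|\hat\varphi\|_{L^2(\Omega\times(-\tau,t))}$.

**Lemma 5.** *System (5) has a solution with $\hat\varphi\in W^{2,1}_{7/5}$. It belongs to $H^{2,1}$ for $t\le0$, and also away from the interface for all $t$. For $t_1\in[-\tau/8,0]$, $\sigma=t_1-t$ and $q=7/5$, we have on $(-\tau,t_1)$*

$$
\|\sigma\nabla\hat\varphi|_\Gamma\|_{\mathbb F,\sigma^\beta}+\|\sigma\psi_t\|_{\mathbb F,\sigma^\beta}\le CN(t_1).\tag{7}
$$

*Proof.* By the bounds on the coefficients, Lemma 1 holds for $L$. Take $q=7/5$ and $\rho=(2\tau-t)^\beta$. Given $\psi_t$, solve for $\hat\varphi$ and evaluate the right side of the second equation in (6). By Lemmas 1 and 2, this affine map has Lipschitz constant $C\tau^\kappa$, so it has a fixed point. Since $q<3/2$, the mismatch between $\varphi(\tau)=0$ and $\psi(\tau)$ does not matter.

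We obtain $\psi\in W^{1,7/5}_t(C^j(\Gamma))\subset H^{3/4}_t(H^2(\Gamma))$ for large $j$. The $H^{2,1}$ statements follow from local parabolic regularity.

Now let $\rho=\sigma^\beta$ and $f=\sigma\hat\varphi$. This radius is smaller than the previous one, so the norms below are finite. We have $Lf=\hat\varphi$, $f(t_1)=0$ and $f|_\Gamma=\sigma\psi$. Lemma 2 and (6) give

$$
\|\sigma\psi\|_{\mathbb G,\rho}\le C\tau^\kappa\|f\|_{\mathbb W,\rho}.
$$

For $k\ge1$, write $\rho^kZ^I\hat\varphi=\sigma^{\beta-1}Z_{i_1}(\rho^{k-1}Z^{I'}f)$. Then (3) gives

$$
\|\hat\varphi\|_{L^q,\rho}\le CN(t_1)+C\tau^{\beta-1/2}\|f\|_{\mathbb W,\rho}.
$$

Apply Lemma 1 to $f$ and absorb. ∎

**Lemma 6.** *Let $u'$ be the solution corresponding to another source $e'$, and let $\epsilon=\|e'-e\|_{L^2}$. As $\epsilon\to0$,*

$$
\iint(e'-e)\varphi=\iint(u'-u)g+o(\epsilon).
$$

*Proof.* Put $B=d_\pm u_\pm$ in $\Omega_\pm(t)$. Multiplying the equations by $\varphi$ gives

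$$
\iint\big(u_t\varphi+\nabla B\cdot\nabla\varphi\big)+\int_\Sigma V\varphi=\iint(P\bar u+e)\varphi,\tag{8}
$$

where $\int_\Sigma$ means $\int dt\int_{\Gamma(t)}dS$. The same identity holds for $u'$, with the same $\varphi$. We subtract the two.

Let $H=\bar h+h$ and $\eta=h'-h$, and put $\eta_\nu=\eta\,\partial_r\cdot\nu$. Both $\eta$ and $\eta_t$ are $O(\epsilon)$. Between the two interfaces, $u'-u$ and $B'-B$ are $O(\epsilon)$, and this region has measure $O(\epsilon)$. Elsewhere, $B'-B=d(u'-u)$. Integrating by parts, the volume terms in (8) therefore contribute

$$
\iint(u'-u)g+\int_\Sigma B'\,(\partial_\nu\varphi_+-\partial_\nu\varphi_-)+o(\epsilon).
$$

On $\Sigma$ we have $B'=-\eta_\nu d_\pm\partial_\nu u_\pm+o(\epsilon)$, with the upper sign where $\eta>0$.

Let $j(r,y)$ be the Jacobian of the normal coordinates. Then $\int_\Sigma V\varphi=\iint H_t\,\varphi\,j\,dy\,dt$. The surface terms in (8) thus contribute

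$$
\iint\psi\,\partial_t\Big(\int_H^{H+\eta}j\,dr\Big)dy\,dt+\iint H_t\,\eta\,\partial_r\varphi_\mp\,j\,dy\,dt+o(\epsilon)
=-\int_\Sigma\eta_\nu\,(D_t\psi-V\partial_\nu\varphi_\mp)+o(\epsilon).
$$

Here we used $\psi(-\tau)=0$, $\eta(\tau)=0$ and $\psi_t-H_t\partial_r\varphi_\mp=D_t\psi-V\partial_\nu\varphi_\mp$.

Now substitute the Stefan condition for $V$. For either sign of $\eta$, the integrands on $\Sigma$ add up to $-\eta_\nu$ times the left side of the third equation in (5). They therefore cancel. ∎

### 3.2. The observability inequality

On $(-\tau,0)$, put $\ell(t)=1/\big((t+\tau)|t|\big)$. We use the Carleman estimate of Fursikov and Imanuvilov [10, Ch. I], in the following form.

There is a smooth function $\alpha>0$ on each $\overline\Omega_\pm$ that takes its maximum value $\alpha^*$ at every boundary point, with the same $\alpha^*$ for both phases. Put $m=e^{-s\alpha^*\ell}$. For $s\ge s_0$ and $f$ vanishing on $\partial\Omega_\pm$,

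$$
\iint e^{-2s\alpha\ell}(s\ell)^3|f|^2+\iint_\Gamma m^2s\ell\,|\partial_\nu f|^2\le C\iint e^{-2s\alpha\ell}|Lf|^2+C\iint_{\omega_0}e^{-2s\alpha\ell}(s\ell)^3|f|^2 .\tag{9}
$$

The constants $s_0$ and $C$ depend on the ellipticity, on the $C^1$ bounds of $a_{ij}$ and on the supremum of $b_i$. They do not depend on $\tau\le1$. The boundary integral is the term of favourable sign in the usual proof. It is often discarded, but it is retained, for instance, in [3].

**Proposition 2.** *If $\tau$ is small and then $\varepsilon$ is small, the solution of (5) satisfies*

$$
N(-\tau/16)\le C_\tau\|\varphi\|_{L^2(\omega_0\times(-\tau,0))}.
$$

*Proof.* Put $\gamma=5/8$, so that $\beta<\gamma<2/3$, and put $\Lambda=s\ell|t|^{-\gamma}$. Norms of $\psi$ without a subscript are in $L^2(\Gamma)$. On $(-\tau,0)$, define

$$
\mathcal I=\iint e^{-2s\alpha\ell}(s\ell)^3|\hat\varphi|^2+\iint_\Gamma m^2s\ell\,\big(|\nabla\hat\varphi_+|^2+|\nabla\hat\varphi_-|^2\big),
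$$

and let $\mathcal O$ be the part of the first integral over $\omega_0$.

*Step 1: lifting the boundary values.* Let $\Phi=\zeta(\Lambda r)\psi$. Its support has thickness $O(1/\Lambda)$, and $e^{-s\alpha\ell}\le Cm$ on it. Since $|\Lambda'|\le C\Lambda^2$,

$$
|L\Phi|\le C\big(|\psi_t|+\Lambda^2|\psi|+\Lambda|\nabla\psi|+|\nabla^2\psi|\big).
$$

Apply (9) to $\hat\varphi-\Phi$. On $\Gamma$ we have $\nabla\Phi=\nabla_\Gamma\psi$. Using $s\ell\le\Lambda$ and interpolation, we obtain

$$
\mathcal I\le C\mathcal O+C\int m^2\Lambda^{-1}\|\psi_t\|^2dt+C\int m^2\big(\Lambda^3\|\psi\|^2+\Lambda^{-1}\|\psi\|_{H^2}^2\big)dt .\tag{10}
$$

By (6), the first integral on the right is at most $Cs^{-2}\mathcal I$. It remains to absorb the second.

*Step 2: early times.* By (6), (7) and the smallness of $A_\pm$,

$$
\int_{-\tau}^{-\tau/4}\|\psi_t\|_{H^2}\,dt\le C_\tau\varepsilon\,N(-\tau/8).\tag{11}
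$$

The backward energy estimate for $\hat\varphi-\zeta(r)\psi$ then gives

$$
N(-\tau/2)\le C_\tau\|\hat\varphi\|_{L^2(\Omega\times(-\tau/2,-\tau/4))}+C_\tau\varepsilon\,N(-\tau/8).
$$

For small $\varepsilon$, the last term can be absorbed into $N(-\tau/2)$ and the norm over $(-\tau/2,-\tau/8)$. Since $\ell$ increases on $(-\tau/2,0)$, it follows that

$$
N(t)^2\le C_\tau e^{2s\alpha^*\ell(t)}\,\mathcal I\qquad\text{for }-\tau/8\le t<0 .\tag{12}
$$

By (11) and (12), the part of the last integral in (10) over $t\le-\tau/4$ is at most $C_{\tau,s}\varepsilon^2\mathcal I$. The same bound holds for $\|\psi(-\tau/4)\|^2$.

*Step 3: high tangential frequencies.* Let $-\tau/4<t<0$. Use (7) with $t_1=t/2$, integrate $\psi_t$ in time, and apply Sobolev's embedding. This gives, for every $k\ge1$,

$$
\|\Delta_\Gamma^k\psi(t)\|\le C|t|^{-1-n\beta}\big(Ck|t|^{-\beta}\big)^{2k}N(t/2).
$$

By the spectral theorem, $\|\psi\|_{H^2}\le C\Lambda^2\big(\|\psi\|+\Lambda^{-2k}\|\Delta_\Gamma^k\psi\|\big)$. Take $k$ to be the integer part of a small multiple of $\Lambda|t|^\beta$. For some $c_1>0$ independent of $\tau$,

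$$
\|\psi\|_{H^2}\le C\Lambda^2\Big(\|\psi\|+|t|^{-1-n\beta}e^{-c_1\Lambda|t|^\beta}N(t/2)\Big).
$$

Because $\gamma>\beta$, we have $c_1\Lambda|t|^\beta\ge2s\alpha^*\ell$ when $\tau$ is small. Also $\ell(t/2)\le2\ell(t)$. By (12), the term containing $N(t/2)$ contributes to (10) at most

$$
C_\tau\,\mathcal I\int_{-\tau/4}^0m^2\Lambda^3|t|^{-2-2n\beta}dt .
$$

The last integral tends to zero as $s\to\infty$.

*Step 4: low tangential frequencies.* On $(-\tau/4,0)$ we have $\frac23\,\ell/|t|\le\ell'\le\ell/|t|$. For large $s$, the weight $W=m^2(s\ell)^2/|t|$ therefore satisfies

$$
-W'\ge\alpha^*m^2(s\ell)^3t^{-2}.
$$

Integrate $(W\|\psi\|^2)'$ and use the Cauchy–Schwarz inequality:

$$
\int_{-\tau/4}^0m^2(s\ell)^3t^{-2}\|\psi\|^2\le C\int_{-\tau/4}^0m^2s\ell\,\|\psi_t\|^2+CW(-\tau/4)\|\psi(-\tau/4)\|^2\le\big(C+C_{\tau,s}\varepsilon^2\big)\mathcal I .
$$

Since $\Lambda^3\le\tau^{1/8}(s\ell)^3t^{-2}$, the remaining part of (10) is at most $(C\tau^{1/8}+C_{\tau,s}\varepsilon^2)\mathcal I$.

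Choose $\tau$ small, then $s$ large, and then $\varepsilon$ small. We obtain $\mathcal I\le C\mathcal O$, and (12) concludes the proof. ∎

## 4. Controllability of the two-phase Stefan problem

All interfaces used as a base in Sections 4.1 and 4.2 are admissible. By openness, so are the moving interfaces constructed there.

### 4.1. Between a trajectory and rest

**Proposition 3.** *In case (F), assume that $\lambda'=0$ and $\bar u=0$ for $t\ge0$. For every small $f\in L^2(O\times(-\tau,0))$ there is $c\in L^2(\omega_0\times(0,\tau))$ such that*

$$
\int_0^\tau c\,dt=0,\qquad\|c\|\le C_\tau\|f\|,
$$

*and the solution with $e=c-f$ satisfies $w(\tau)=0$. If $\bar u$ and $f$ vanish in one phase, then so do $c$ and $w$.*

*Proof.* First fix a small $h$ with the regularity of Proposition 1. Consider the linear Dirichlet heat equation in the corresponding moving phases, on $(0,\tau)$. We claim that any datum $w_0\in L^2$ can be driven to zero by a control with zero time mean and norm at most $C_\tau\|w_0\|$.

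By (9), there is a linear null control operator $\mathcal N$ on $(\tau/2,\tau)$, bounded uniformly in $h$.

Next let $\mu\in L^2(\omega_0)$, and consider the static phases, where $h=0$. By null controllability, we can go from $0$ to the steady state with source $\mu$ during $(\tau/8,3\tau/8)$. Extend this controlled solution by constants in time, mollify it in time, and differentiate it. We obtain a control $k(\mu)$ on $(0,\tau/2)$, linear and bounded in $\mu$, with $\int k(\mu)\,dt=\mu$, that leads from $0$ to $0$.

In the moving phases, $k(\mu)$ leaves at time $\tau/2$ a residue $R\mu$, and $\|R\|\to0$ as $h\to0$. Let $w_1$ be the uncontrolled evolution of $w_0$ at time $\tau/2$. The control $k(\mu)+\mathcal N(w_1+R\mu)$ drives $w_0$ to zero. It has zero mean if

$$
\mu+\int\mathcal NR\mu\,dt=-\int\mathcal Nw_1\,dt ,
$$

and a Neumann series solves this equation. The claim follows.

Now consider the nonlinear solution with $e=c-f$. By causality, its state at $t=0$ does not depend on $c$, and it has size at most $C_\tau\|f\|$. Let $\mathcal B$ be the set of zero-mean controls of norm at most $C'_\tau\|f\|$, with $C'_\tau$ large.

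To $c\in\mathcal B$, associate the set of elements of $\mathcal B$ that drive $w(0)$ to zero for the linear equation in the phases generated by $c$. This set is nonempty and convex. By item 3 of Proposition 1, the graph of this map is weakly closed. The Kakutani–Fan–Glicksberg theorem gives a fixed point. Since $\bar u=0$ for $t\ge0$, the function $w$ solves that same linear problem, so $w(\tau)=0$.

For the last assertion, use only controls supported in the other phase. ∎

**Proposition 4.** *In case (B), for every small $f\in L^2(O\times(-\tau,-\tau/16))$ there is $c\in L^2(\omega_0\times(-\tau,0))$ such that $\|c\|\le C_\tau\|f\|$ and the solution with $e=c-f$ satisfies $w(\tau)=0$.*

*Proof.* Let $\varepsilon$ be as in Proposition 2, and assume $\|f\|\le\varepsilon/2$. For $k>0$ and $a\in[0,1]$, set

$$
v(a)=\min_{\|c\|\le\varepsilon/2}\Big(\|c\|^2+k\|w\|^2_{L^2(\omega_0\times(0,\tau))}\Big),
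$$

where $w$ corresponds to $e=c-af$. By Proposition 1, the minimum is attained, $v$ is Lipschitz, and $v(0)=0$.

Suppose $v(a)<\varepsilon^2/4$. Then any minimizer $c$ is interior. Let $\varphi$ solve (5) along the corresponding solution, with $g=kw1_{\omega_0\times(0,\tau)}$. Varying $c$ and using Lemma 6, we find $c=-\varphi$ on $\omega_0\times(-\tau,0)$.

Now keep $c$ fixed and vary $a$. By Lemma 6 and Proposition 2, the upper right derivative of $v$ satisfies

$$
D^+v(a)\le2\Big|\iint f\varphi\Big|\le2C_\tau\|f\|\,\|c\|\le2C_\tau\|f\|\sqrt{v(a)} .
$$

If $C_\tau\|f\|<\varepsilon/2$, a continuity argument gives $v(1)\le C_\tau^2\|f\|^2$, uniformly in $k$.

Let $k\to\infty$ and take a weak limit of the minimizers. For the limit control, $w=0$ on $\omega_0\times(0,\tau)$. For $t>0$, $w$ solves the homogeneous heat equation in each phase, and the phases are connected. Spatial analyticity gives $w=0$ for $t>0$. ∎

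**Corollary 2.** *Consider the state of a regular trajectory at a time when its interface is admissible. In an arbitrarily short time, this state can be driven to some rest state. It can also be reached from some rest state.*

*Proof.* Denote the trajectory by $(u^*,\Gamma^*)$ and its control by $c^*$. Take the given interface as $\Gamma$. Use the time of the trajectory as the parameter $\lambda$, and its normal derivatives as $a_\pm$. Let $\lambda'=\theta$ be a rescaled Gevrey cut-off, chosen as follows.

- To reach the state, let $\theta=0$ for $t\le-\tau/4$, $\theta=1$ for $t\ge-\tau/8$, and $\lambda(\tau)=0$.
- To leave the state, let $\theta=1$ near $-\tau$, $\theta=0$ for $t\ge-\tau/2$, and $\lambda(-\tau)=0$.

Translate the time of $u^*$ so that the given state occurs at $t=\tau$ in the first case and at $t=-\tau$ in the second. Let $\zeta_1(r)=1$ for $|r|\le3\delta$, with support in $|r|<4\delta$. Set

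$$
\bar u=\zeta_1\tilde u+(1-\zeta_1)\theta u^* .
$$

Then $\bar u=u^*$ where $\theta=1$, and $\bar u=0$ where $\theta=0$. Thus $P\bar u-\theta c^*$ is supported in $\overline O$ and in the transition interval of $\theta$.

Apply Lemma 4 to this difference, with $I=(-\tau/2,-\tau/16)$ in the first case and $I=(-\tau,0)$ in the second. Replace $\bar u$ by $\bar u-z$. This does not change $\tilde u$, so it does not change the smallness thresholds. The new source is a control in $\omega_0$ plus an arbitrarily small $f$.

Apply Proposition 4 in the first case and Proposition 3 in the second. In the first case, $h(\tau)=0$ and $w(\tau)=0$, so the given state is reached exactly. In both cases the temperature vanishes at the other end, and the interface there is analytic by Proposition 1. ∎

### 4.2. Moving the interface with one phase

Call two admissible analytic interfaces *equivalent*, written $\Gamma\sim\Gamma'$, if each of the two rest states can be driven to the other in an arbitrarily short time. We require admissible intermediate interfaces and controls that vanish near $\Sigma$. This is an equivalence relation.

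We now heat only one phase, denoted by $G$, and keep the other at temperature zero. If $G$ is the solid, we change the signs of $u_-$ and $c$. In either case the outward speed of $G$ is $-d\,\partial_{\nu_G}u$. From here on, $O$ denotes the component of $O$ contained in $G$.

Let $\mu\in L^2(\Omega)$ vanish outside $G$ and near $\Gamma$. We say that $\mu$ *represents* $G$ if the solution $U\in H^2\cap H_0^1(\Omega)$ of

$$
\Delta U=1_G-\mu
$$

vanishes outside $G$. Let $\mathcal Z(O)$ be the set of functions in $H^2\cap H^1_0(\Omega)$ that vanish outside $O$, and put

$$
\mathcal V(O)=L^2(\omega\cap O)+\Delta\mathcal Z(O).
$$

If $\omega$ meets $O$, this space is dense in $L^2(O)$. Indeed, a function orthogonal to it is harmonic and vanishes on $\omega\cap O$.

We need four facts about representing masses.

**(R1)** *Every phase with analytic interface is represented by some $\mu$.* Solve $\Delta U=1$ with zero Cauchy data on $\Gamma$ by the Cauchy–Kovalevskaya theorem, and cut off inside $G$. For an analytic family of interfaces, this gives masses that are continuous in $L^2$ and supported at a uniform distance from the interfaces.

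**(R2)** *Suppose $\mu\in L^2(O)$ represents $G$. Then $\mu'\in L^2(O)$ represents $G$ if and only if $\mu'-\mu\in\Delta\mathcal Z(O)$.* The difference of the two potentials is harmonic outside $\overline O$, so unique continuation applies.

**(R3)** *Consider a one-phase solution with source $F$ supported in $\overline O$, with interfaces in $\{|r|<\delta\}$, and with zero temperature at both ends. If $\mu\in L^2(O)$ represents the initial phase, then $\mu+\int F\,dt$ represents the final one.*

To see this, extend $u$ by zero. Then $\partial_t(u+1_{G(t)})=d\Delta u+F$ in $\Omega$. The new potential is therefore $U+d\int u\,dt$. It is harmonic in the other phase at the final time and vanishes on an open subset of that phase. Hence it vanishes on all of it.

**(R4)** *Given a bound on $\|\mu\|_{L^2(O)}$, two phases that are sufficiently $C^3$-close to $G$ and represented by the same $\mu$ coincide.*

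Let $U',U''$ be their potentials. Near its interface, each has uniform $C^{2,1/2}$ bounds by Schauder's estimates. On the interface, its gradient is zero and its second normal derivative equals $1$. So each potential is nonnegative in a collar of uniform width. In particular, $U'=0\le U''$ on $G''\setminus G'$. It follows that

$$
\Delta(U'-U'')=1_{G'}-1_{G''}\ge0\quad\text{on }\{U'>U''\}.
$$

Thus $U'\le U''$. By symmetry, $U'=U''$, and so $G'=G''$.

For a constant $\rho$, let $\mathcal A_\rho$ be the space of functions on $\Gamma$ with $\|h\|_{C^{2,1/2},\rho}<\infty$.

**Lemma 7.** *For any analytic interface $\Gamma$ there are $\rho>0$ and an analytic map $\Theta$ from a ball around $0$ in $L^2(O)$ into $\mathcal A_\rho$, with $\Theta(0)=0$, having the following property. If $\mu\in L^2(O)$ represents $G$, then $\mu+e$ represents the phase bounded by the graph of $\Theta(e)$.*

*Proof.* For a small graph $h$, let $\pi$ solve $-\Delta\pi=e$ in the corresponding phase, with zero Dirichlet data. We solve the Hele-Shaw equation in which the outward speed is $-\partial_{\nu_G}\pi$.

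Flatten by $r\mapsto r+\zeta(r)h(y)$, and remove the rough part of the source by a cut-off, as in Proposition 1. The commutator argument of Lemma 1 applies, with elliptic Schauder estimates and a small constant radius. It shows that the equation has the form $h'=\mathcal H(h)e$. Here $\mathcal H$ is holomorphic and bounded on a ball of $\mathcal A_\rho$, with values in the linear maps from $L^2(O)$ to the space with norm $\|\cdot\|_{C^{1,1/2},\rho}$. These bounds are uniform for $\rho$ in a small interval. Consequently,

$$
\|\mathcal H(h)e\|_{\mathcal A_{\rho'}}\le\frac{C\|e\|}{\rho-\rho'}\qquad\text{for }\rho'<\rho .
$$

For small $e$, the abstract Cauchy–Kovalevskaya theorem [18] gives a solution up to time $1$, starting from $h=0$ and holomorphic in $e$. Let $\Theta(e)$ be its value at time $1$.

Extending $\pi$ by zero, we have $\partial_t1_{G(t)}=\Delta\pi+e$. We conclude as in (R3). ∎

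We identify $\Theta(e)$ with its graph. When $\Gamma$ is admissible, we shrink the ball so that all these graphs are admissible.

**Lemma 8.** *Let $\Gamma$ be admissible, and let $e,e'$ belong to that ball. If $e'-e\in\mathcal V(O)$, then $\Theta(e)\sim\Theta(e')$.*

*Proof.* Choose $\mu$ representing $G$ by (R1), with $\delta$ small enough that $\mu\in L^2(O)$. Write $e'-e=f_1+\Delta z$ with $f_1\in L^2(\omega\cap O)$. The family

$$
\Gamma_\lambda=\Theta\big(e+\lambda(e'-e)\big),\qquad0\le\lambda\le1,
$$

is analytic. By Lemma 7 and (R2), its phases are represented by $\mu_\lambda=\mu+e+\lambda f_1$.

Fix $M_0>0$ and $\lambda_0\in[0,1]$. We claim that, for all small $\tau$, the rest states $\Gamma_{\lambda_0}$ and $\Gamma_{\lambda_0\pm M_0\tau}$ can be joined in time $2\tau$, in either direction.

Use $\Gamma_{\lambda_0}$ as the base interface, with a thinner collar and the corresponding larger set $O$. Choose the fluxes $a_\pm$ to be zero in the unheated phase and determined by the Stefan condition in $G$. Take a clock that goes from one of the two parameters, $\lambda_a$, to the other, $\lambda_b$, with $\lambda'$ supported in $I=(-\tau,0)$. Put $\bar u=\zeta_1\tilde u$ and $F=P\bar u$.

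By (R3) and (R2),

$$
\int F\,dt=(\lambda_b-\lambda_a)f_1+\Delta z_1,\qquad z_1\in\mathcal Z(O).
$$

Let $\varrho\in C_c^\infty(I)$ have integral one. The function

$$
F+d^{-1}P(\varrho z_1)-(\lambda_b-\lambda_a)\varrho f_1
$$

has zero time mean. Apply the second part of Lemma 4 to it, and modify $\bar u$ inside $O$ accordingly. The source becomes $c_0+f$, where $c_0$ is supported in $\omega$, $\int c_0\,dt=(\lambda_b-\lambda_a)f_1$, and $f$ is arbitrarily small.

Proposition 3 now gives a one-phase solution from the rest state $\Gamma_{\lambda_a}$ to a rest state arbitrarily close to $\Gamma_{\lambda_b}$. Its control is $c_0+c$, with $\int c\,dt=0$. By (R3), its final phase is represented by $\mu_{\lambda_b}$. By (R4), its final interface is exactly $\Gamma_{\lambda_b}$. This proves the claim.

By Cousin's covering lemma, $[0,1]$ has a finite partition such that the claim applies to each subinterval, with one of its endpoints as $\lambda_0$. The total time is $2/M_0$, which is arbitrarily small. Rest states can be held for any remaining time. ∎

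### 4.3. Proof of the main result

The next lemma says that a phase can advance along any monotone path, up to an arbitrarily small error.

**Lemma 9.** *Let $\Gamma_\lambda$, $0\le\lambda\le1$, be the linear interpolation between two analytic graphs over an analytic interface. Assume that the phase $G_\lambda$ strictly expands, and that $\Gamma_\lambda$ is admissible for $\lambda<1$.*

1. *There are interfaces equivalent to $\Gamma_0$, lying strictly between $\Gamma_0$ and $\Gamma_1$, that converge to $\Gamma_1$ in a fixed space $\mathcal A_\rho$ over $\Gamma_1$.*
2. *If $\Gamma_1$ is admissible, and both $G_0$ and $G_1$ are represented by masses in $L^2(\omega)$, then $\Gamma_0\sim\Gamma_1$.*

*Proof.* Take masses $\mu_\lambda$ from (R1). Choose $\delta$ small, so that $\mu_\lambda$ is supported in

$$
O_\lambda=\{x\in G_\lambda:\operatorname{dist}(x,\Gamma_\lambda)>9\delta\}
$$

and $\omega$ meets $O_0$. Define $O'_\lambda$ in the same way with $3\delta$, and let $\Theta_\lambda$ be the map of Lemma 7 for $\Gamma_\lambda$ and $O'_\lambda$.

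By monotonicity, $O_0\subset O_\lambda$. Therefore

$$
\mathcal E_\lambda=\mu_0-\mu_\lambda+\mathcal V(O_\lambda)
$$

is a dense affine subspace of $L^2(O_\lambda)$. Let $\lambda<1$. By Lemma 8, the interfaces $\Theta_\lambda(e)$ with small $e\in\mu_0-\mu_\lambda+\mathcal V(O'_\lambda)$ all lie in one equivalence class $\mathcal C_\lambda$.

Let $\lambda'$ be close to $\lambda\in[0,1]$, and let $e\in\mathcal E_{\lambda'}$ be small. Then $O_{\lambda'}\subset O'_\lambda$, and (R4) gives

$$
\Theta_{\lambda'}(e)=\Theta_\lambda(e+\mu_{\lambda'}-\mu_\lambda),\tag{13}
$$

because both phases are represented by $\mu_{\lambda'}+e$. The argument on the right belongs to $\mu_0-\mu_\lambda+\mathcal V(O'_\lambda)$. Hence $\mathcal C_\lambda$ is locally constant on $[0,1)$. Since $0\in\mathcal E_0$, it is the class of $\Gamma_0$.

For item 1, use (13) with $\lambda=1$. Let $\lambda'\uparrow1$, and take $e$ very small depending on $\lambda'$.

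In item 2, the class is constant on all of $[0,1]$. By (R2), with $\delta$ small, we have $0\in\mathcal E_1$. So $\Gamma_1=\Theta_1(0)$ belongs to this class. ∎

**Lemma 10.** *If two analytic interfaces $\Gamma,\Gamma'$ are joined by an isotopy of admissible interfaces, then $\Gamma'$ is a $C^\infty$ limit of interfaces equivalent to $\Gamma$.*

*Proof.* Every smooth admissible interface is a graph of height less than some $\eta$ over an analytic interface, where all graphs of height at most $3\eta$ are admissible. Let $h,h'$ be two analytic graphs with $|h|,|h'|<\eta$.

Apply Lemma 9 to the liquid, to go from $h$ to an equivalent graph close to the constant $2\eta$. Then apply it to the solid, to go from there to an equivalent graph arbitrarily close to $h'$.

Finitely many such neighbourhoods cover the isotopy, with consecutive ones overlapping. Choose an analytic interface in each overlap and repeat the construction. ∎

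**Proof of Theorem 3.** By Corollary 2, we can drive the initial state to a rest state $\Gamma^a$. We can also reach the final state from a rest state $\Gamma^b$. Both steps take arbitrarily little time and use admissible interfaces. It remains to show that $\Gamma^a\sim\Gamma^b$.

All graphs over $\Gamma^\flat$ with $0<h\le\delta_0$ are admissible. By Lemma 10, $\Gamma^a$ is equivalent to such a graph. Now let the solid expand towards $\Gamma^\flat$. Item 1 of Lemma 9 gives graphs $h_j>0$, equivalent to $\Gamma^a$, with $h_j\to0$ in a fixed space $\mathcal A_\rho$. The same holds for $\Gamma^b$, and we may use the same $\rho$.

Graphs that are small in $\mathcal A_\rho$ are uniformly analytic. Hence there is $\delta_2\in(0,\delta_0/2)$ such that, for each of them, the equation $\Delta U=1$ with zero Cauchy data on the graph has a solution on $\{|r|<2\delta_2\}$.

Glue this solution, across the layer $\{-\delta_2\le r\le-\delta_2/2\}$, to the solution of $\Delta U=1$ in the liquid of $\Gamma^\flat$ with zero Dirichlet data. The liquid bounded by the graph is then represented by a mass supported in this layer. The layer lies in $\omega$.

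Choose a constant $a_0>0$ that is small in $\mathcal A_\rho$, and then $j$ so large that $h_j<a_0$. Item 2 of Lemma 9, applied to the liquid, shows that the graph $h_j$ is equivalent to $\{r=a_0\}$. Thus

$$
\Gamma^a\sim\{r=a_0\}\sim\Gamma^b .
$$

Concatenating the controls proves Theorem 3, and with it Theorems 1 and 2. ∎

## 5. Additional comments

### 5.1. Physical solutions are regular

Analyticity for graph interfaces over $\mathbb R^{n-1}$ was proved by Prüss, Saal and Simonett [20]. We give the argument in our geometry, using Angenent's parameter trick [2].

We rely on the Schauder theory of the linearized two-phase problem [4, 5]. Let $\Sigma$ be smooth, let $k_\pm>0$ and $b$ be smooth, and let $0<\alpha<1$. On a short time interval, consider the operator

$$
(y_\pm,\eta)\longmapsto\Big(Py_\pm,\ \ y_\pm|_\Sigma-k_\pm\eta,\ \ D_t\eta+b\eta+d_+\partial_\nu y_+-d_-\partial_\nu y_-\Big).
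$$

Its domain consists of the functions $y_\pm,\eta\in C^{2+\alpha,1+\alpha/2}$ with $D_t\eta\in C^{1+\alpha,(1+\alpha)/2}$ and $y=0$ on $\partial\Omega$. It is an isomorphism onto

$$
C^{\alpha,\alpha/2}\times C^{2+\alpha,1+\alpha/2}\times C^{1+\alpha,(1+\alpha)/2}.
$$

In all these spaces, functions vanish at the initial time together with their available time derivatives.

**Proposition 5.** *A physical solution is a regular trajectory in the interior of its time interval.*

*Proof.* By Hopf's lemma, $k_\pm=-\partial_\nu u_\pm>0$ on $\Sigma$. Fix $(t_*,y_*)\in\Sigma$ and a short interval around $t_*$. Let $\theta(t)$ be a cut-off supported in this interval and equal to $1$ near $t_*$. Let $\chi(t,x)$ equal $1$ near $\Sigma$ and vanish near $\partial\Omega$. For small $(\lambda,z)\in\mathbb R\times\mathbb R^n$, pull the solution back by

$$
(t,x)\mapsto\big(t+\lambda\theta(t),\ x+\theta(t)\chi(t,x)z\big).
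$$

The resulting equations depend analytically on $(\lambda,z)$. Near $\Sigma$, their coefficients do not depend on $x$.

Write the new interface as a normal graph $\eta$ over $\Sigma$, and flatten it in the region where $\chi=1$. We obtain an equation in the spaces above that is analytic in the unknowns and in $(\lambda,z)$. Let $\hat y$ be the variation of the flattened temperature. After the substitution $y=\hat y-\zeta\eta\,\partial_\nu u$, the linearization at $(\lambda,z)=0$ is the operator above.

The implicit function theorem shows that the pulled-back solution depends analytically on $(\lambda,z)$. In particular, the point

$$
y_*+z+\eta(\lambda,z;t_*,y_*)\,\nu(t_*,y_*)\ \in\ \Gamma(t_*+\lambda)
$$

depends analytically on $(\lambda,z)$, and so do the gradients $\nabla u_\pm$ at this point. Restricting $z$ to the tangent plane gives an analytic parametrization of $\Sigma$ with analytic Cauchy data. The Cauchy–Kovalevskaya and Holmgren theorems then give the analytic extensions of $u_\pm$. ∎

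To prove Corollary 1, follow the first physical solution for a short time, and join the second shortly before $T$. The geometric hypotheses are open conditions, so they hold at these two times.

### 5.2. Other geometries and open questions

Theorem 3 also covers interfaces that cannot be shrunk. For example, let the liquid and the solid be two shells in an annular domain. It suffices that $\omega$ contain a thin shell in the liquid, whose outer boundary is analytic and admissibly isotopic to both interfaces after a small outward shift, and a ball in the solid. The roles of the two phases can of course be exchanged.

Our arguments leave three questions open:

- whether two small balls suffice for every topology when the interface must avoid them;
- how the control cost grows as $T\to0$;
- which targets can be reached when $u_+\ge0\ge u_-$ is imposed at all times.
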